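\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=31mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{definition}{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title{Loewner energy, M\"obius energy and $\beta$-numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
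Let $\Gamma$ be a Jordan curve on the Riemann sphere. Three quantities measure
its deviation from a circle or a line:
\begin{enumerate}
\item the Loewner energy $I$, a sum of Dirichlet integrals over the two sides
of $\Gamma$;
\item the normalized M\"obius energy $M$, a double integral along $\Gamma$;
\item the sum $\B$ of the squares of Jones's $\beta$-numbers.
\end{enumerate}
Bishop proved that they are finite for the same curves and asked how they are
related. We express $I$ as a determinant and $M$ as a trace of one operator, and
prove that $\frac{\pi^2}{6}I\le M\le CI\log(2+I)$ with an absolute constant $C$.
Neither $\pi^2/6$ nor the logarithm can be improved. For curves through
$\infty$, the quantities $\B$ and $I$ are comparable with absolute constants.
\end{abstract}

\section{Introduction and results}

Weil--Petersson curves appear in Teichm\"uller theory, in the large deviations
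of SLE and in geometric knot theory, and they can be measured in several ways.
We compare three of these measurements, with constants that do not depend on the
curve. Unless a dependence is indicated, $C$ is a positive absolute constant
which may change from line to line, and $T$ is the unit tangent of $\Gamma$.

The Loewner energy $I(\Gamma)$ of a Jordan curve was introduced in \cite{RW}. It
is M\"obius invariant and vanishes only on circles. It is finite exactly for the
Weil--Petersson curves \cite{Wang}, and these are chord-arc \cite{B1}. We need
two formulas for it. Suppose first that $\infty\in\Gamma$. Let $f_\pm$ map the
upper and lower half-planes conformally onto the two sides $\Omega_\pm$ of
$\Gamma$, fixing $\infty$, and put $v_\pm=(\arg f_\pm')\circ f_\pm^{-1}$. Wang
\cite{Wang} proved that
\begin{equation}\label{wang}
 \pi I(\Gamma)=\iint_{\Omega_+}|\nabla v_+|^2\,dA
 +\iint_{\Omega_-}|\nabla v_-|^2\,dA .
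\end{equation}
Suppose next that $\Gamma$ is bounded, with sides $\Omega_i$ and $\Omega_e$.
After a dilation there is a conformal map $g(z)=z+O(1)$ of $\{|z|>1\}$ onto
$\Omega_e$. The Grunsky matrix $G=(\sqrt{kl}\,a_{kl})$ is defined by
\[
 \log\frac{g(z)-g(w)}{z-w}=-\sum_{k,l\ge1}a_{kl}z^{-k}w^{-l}.
\]
For a Weil--Petersson curve, $G$ is Hilbert--Schmidt, $\|G\|<1$, and by
\cite{TT,Wang}
\begin{equation}\label{tt}
 I(\Gamma)=-12\log\det(1-GG^*).
\end{equation}

O'Hara's M\"obius energy \cite{OH} of a rectifiable curve with arc distance
$d_\Gamma$ is
\[
 E(\Gamma)=\iint_{\Gamma\times\Gamma}
 \left(\frac1{|z-\zeta|^2}-\frac1{d_\Gamma(z,\zeta)^2}\right)|dz|\,|d\zeta| .
\]
We set $M=E-4$ for bounded curves and $M=E$ for curves through $\infty$. Then
$M$ is M\"obius invariant and vanishes on circles \cite{FHW}. The cosine formula
of Doyle and Schramm (see \cite{KS}) reads
\begin{equation}\label{cos}
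 M(\Gamma)=\iint_{\Gamma\times\Gamma}
 \frac{1-\cos\theta}{|z-\zeta|^2}\,|dz|\,|d\zeta|,
 \qquad e^{i\theta}=T(z)T(\zeta)\frac{|z-\zeta|^2}{(z-\zeta)^2}.
\end{equation}
Its integrand is M\"obius invariant, because $dz\,d\zeta/(z-\zeta)^2$ is.

For a dyadic square $Q$ of side $\ell(Q)$, let $3Q$ be the concentric open
square of side $3\ell(Q)$. Following Jones \cite{Jones}, put
\[
 \beta(Q)=\frac1{\ell(Q)}\inf_{\text{lines }\Lambda}\
 \sup_{z\in\Gamma\cap3Q}\dist(z,\Lambda),
 \qquad \B(\Gamma)=\sum_Q\beta(Q)^2,
\]
where $\beta(Q)=0$ if $3Q$ misses $\Gamma$.

Bishop \cite{B1,B2} showed that $I$, $M$ and $\B$ are finite for the same closed
curves. Among the questions accompanying this work, he asked for explicit
relations between the Loewner energy and the geometric quantities, beginning
with the M\"obius energy and the $\beta^2$-sum. To our knowledge, no formula was
available, and it was not known whether these quantities are comparable with
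constants independent of the curve.

Our answer involves the Kerzman--Stein operator \cite{KSt}. For a bounded
chord-arc curve, $L^2(\Gamma)$ is the topological direct sum of the Hardy space
$E^2(\Omega_i)$ and the space $E_0^2(\Omega_e)$ of exterior Hardy functions
vanishing at $\infty$ \cite{David}. The projection $\mathcal C$ onto the first
along the second is the Cauchy integral. We write $\A=\mathcal C-\mathcal C^*$.

\begin{theorem}[Main Theorem]\label{main}
In parts {\rm(1)--(3)}, let $\Gamma$ be a Weil--Petersson curve.
\begin{itemize}
\item[{\rm(1)}] If $\Gamma$ is bounded, then $\A$ is Hilbert--Schmidt and
\[
 I(\Gamma)=12\log\det(1+\A^*\A),\qquad M(\Gamma)=2\pi^2\tr(\A^*\A).
\]
Consequently $M(\Gamma)\ge\frac{\pi^2}{6}I(\Gamma)$. Equality holds only for
circles, and the constant $\pi^2/6$ cannot be increased.
\item[{\rm(2)}] $M(\Gamma)\le C\,I(\Gamma)\log(2+I(\Gamma))$.
\item[{\rm(3)}] If $\infty\in\Gamma$, then
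$C^{-1}I(\Gamma)\le\B(\Gamma)\le C\,I(\Gamma)$.
\item[{\rm(4)}] There are smooth curves $\Gamma_n$ with $I(\Gamma_n)\to\infty$
and
\[
 M(\Gamma_n)\ge C^{-1}I(\Gamma_n)\log(2+I(\Gamma_n)).
\]
\end{itemize}
\end{theorem}

Thus the Loewner energy is comparable to the $\beta^2$-sum but not to the
M\"obius energy.

Our approach to part (2) resembles that of Wei and Zinsmeister \cite{WZ}, who study
when the Douglas integral of a function on $\Gamma$ is dominated by the
Dirichlet integrals of its harmonic extensions. They localize both sides to a
disk by a cutoff function. The double integral then sees the \emph{square} of
the density of arclength in the disk, the Dirichlet integral bounds this square,
and an iteration across scales gives Ahlfors regularity. Now \eqref{cos} is a
Douglas-type integral for the direction of $\Gamma$, and \eqref{wang} is the
Dirichlet integral of the same direction, so a similar localization is available. A
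bound for the largest density is not enough here, and we replace the iteration
by a count of the disks in which the density exceeds a given level. Adding up
the levels produces the logarithm.

\begin{remark}
We also use the following earlier ideas. Viklund and Wang \cite{VW} viewed
$\Gamma$ as a flow line of the field $e^{iv_\pm}$. The limit in
Lemma~\ref{gram} is due to Johansson \cite{Joh}; we include a short proof by the
Schur function method of Bump and Diaconis \cite{BD}. The trace formula in part
(1) is a restatement of \eqref{cos}, and we do not claim it as new; see
\cite{BB} for the M\"obius geometry of the Kerzman--Stein kernel. We do not find
the best constants in parts (2) and (3), and we do not treat the other
quantities in Bishop's question, such as renormalized area.
\end{remark}

Section~\ref{sec:dens} contains the local estimates. Sections~\ref{sec:1},
\ref{sec:2} and \ref{sec:3} prove parts (1), (2) and (3), and
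Section~\ref{sec:4} gives the example.

\section{The density of arclength}\label{sec:dens}

In this section $\Gamma$ is a $C^\infty$ Jordan curve on the sphere through
$\infty$, oriented with $\Omega_+$ on its left, and $I=I(\Gamma)$. Set
$u=e^{iv_\pm}$ and $\rho=|\nabla v_\pm|$ on $\Omega_\pm$. Both boundary values
of $u$ equal $T$. Hence $u$ is locally Lipschitz on $\C$, and
\[
 |u|=1,\qquad u|_\Gamma=T,\qquad |\nabla u|=\rho,\qquad
 \iint_\C\rho^2\,dA=\pi I .
\]

\begin{definition}
For $x\in\C$ and $r>0$, let $L_x(r)=\operatorname{length}(\Gamma\cap B(x,r))$ and
\[
 \eps(x,r)=r\left(\frac1{|B(x,5r)|}\iint_{B(x,5r)}\rho^{4/3}\,dA\right)^{3/4}.
\]
\end{definition}

\begin{lemma}\label{local}
There is an absolute constant $\eps_0>0$ with the following property. For every
$x$ and $r$ there is $c\in\C$ with $|c|=1$ such that, writing $\eps=\eps(x,r)$:
\begin{itemize}
\item[{\rm(i)}] $(L_x(r)/r)^2\le C(1+\eps^2)$;
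\item[{\rm(ii)}] $\int_{\Gamma\cap B(x,4r)}|T-c|^2\,|dz|\le C\eps^2r$;
\item[{\rm(iii)}] if $\eps\le\eps_0$, then
$|\im(\bar c(z-\zeta))|\le C\eps r\le r/16$ for all
$z,\zeta\in\Gamma\cap B(x,r)$.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume $x=0$ and $r=1$. If $F\ge0$ is Lipschitz with compact support,
Stokes' theorem gives
\begin{equation}\label{trace}
 \int_\Gamma F\,|dz|=\int_\Gamma F\bar u\,dz
 =2i\iint_{\Omega_+}\bar\partial(F\bar u)\,dA
 \le\iint_\C\bigl(|\nabla F|+F\rho\bigr)\,dA .
\end{equation}
Fix a Lipschitz cutoff $0\le\chi\le1$, equal to $1$ on $B(0,4)$ and to $0$
outside $B=B(0,5)$. The choice $F=\chi$ gives $L_0(4)\le C(1+\eps)$, which
proves (i).

Let $c$ be a point of the unit circle closest to the mean $u_B$. Then
$|u-c|\le2|u-u_B|$, so the Sobolev--Poincar\'e inequality gives
$\|u-c\|_{L^4(B)}\le C\eps$. Take $F=\chi|u-c|^2$ in \eqref{trace}. Since
$|u-c|\le2$, the right side is at most
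\[
 C\iint_B\bigl(|u-c|^2+|u-c|\rho\bigr)\,dA\le C\eps^2
\]
by H\"older's inequality. This is (ii).

For (iii), rotate so that $c=1$. For $z\in\Gamma\cap B(0,1)$, let $\gamma_z$ be
the arclength parametrization with $\gamma_z(0)=z$, and let
$\alpha_z=\gamma_z([-3,3])\subset B(0,4)$. By (ii),
\[
 |\gamma_z(t)-z-t|\le C\eps\le\tfrac12\qquad(|t|\le3)
\]
if $\eps_0$ is small. Thus $\alpha_z$ meets every line $\{\re w=a\}$ with
$|a|\le1$.

Suppose that $\alpha_z$ and $\alpha_\zeta$ are disjoint. Almost every such line
is transverse to $\Gamma$ and meets it at least twice in $B(0,4)$. Along the
line one alternately enters and leaves $\Omega_+$, so $\re T$ has opposite signs
at consecutive crossings. Hence the set
$\{w\in\Gamma\cap B(0,4):\re T(w)<0\}$ projects onto almost all of $[-1,1]$, and
has length at least $2$. On this set $|T-1|^2\ge2$, which contradicts (ii) for
small $\eps_0$.

So the two arcs meet. The subarc from $z$ to $\zeta$ then lies in $B(0,4)$ and
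has length at most $6$. Integrating $\im T$ along it and using (ii), we get
$|\im(z-\zeta)|\le C\eps$. Finally decrease $\eps_0$ so that $C\eps_0\le1/16$.
\end{proof}

For a dyadic square $Q$ with center $x_Q$, put $B_Q=B(x_Q,4\ell(Q))$ and
$\eps_Q=\eps(x_Q,4\ell(Q))$. A square for which $3Q$ meets $\Gamma$ is called
\emph{flat} if $\eps_Q\le\eps_0$, and \emph{rough} otherwise.

\begin{lemma}\label{count}
For every $Q$ we have $\eps_Q\le C\sqrt I$. Moreover,
\[
 \#\{Q:\eps_Q>\lambda\}\le\frac{CI}{\lambda^2}\quad(\lambda>0),
 \qquad \sum_{Q\ \mathrm{flat}}\eps_Q^2\le CI .
\]
\end{lemma}

\begin{proof}
The first bound is H\"older's inequality. Let
$H=(\mathcal M\rho^{4/3})^{3/4}$, where $\mathcal M$ is the uncentered
Hardy--Littlewood maximal operator. Since $\mathcal M$ is bounded on $L^{3/2}$,
we have $\iint H^2\,dA\le CI$. Also
\begin{equation}\label{max}
 \eps_Q\le4\ell(Q)H(w)\qquad(w\in B_Q).
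\end{equation}
If $w\in Q$ and $\eps_Q>\lambda$, then $\ell(Q)>\lambda/(4H(w))$. Summing a
geometric series,
\[
 \#\{Q:\eps_Q>\lambda\}
 =\iint_\C\ \sum_{Q\ni w,\ \eps_Q>\lambda}\ell(Q)^{-2}\,dA(w)
 \le\frac{C}{\lambda^2}\iint_\C H^2\,dA .
\]

Now let $Q$ be flat, with side $\ell$. Choose $z\in\Gamma\cap3Q$, take $c$ from
Lemma~\ref{local}, and set $D_Q=B(z+ic\ell,\ell/4)$. By
Lemma~\ref{local}(iii), $\Gamma\cap B_Q$ lies within $\ell/4$ of the line
$z+c\R$. Since $D_Q\subset B(x_Q,3.5\ell)$, it follows that
\[
 \ell/2\le\dist(w,\Gamma)\le5\ell/4\qquad(w\in D_Q).
\]
Thus the disks $D_Q$ have bounded overlap. By \eqref{max},
$\eps_Q^2\le C\iint_{D_Q}H^2\,dA$, and summing over $Q$ completes the proof.
\end{proof}

\section{Part (1) of Theorem \ref{main}}\label{sec:1}

Let $\Gamma$ be a bounded Weil--Petersson curve, normalized as in \eqref{tt}.
The cosine formula is often stated for smooth curves, so we first check it in
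the generality that we need.

\begin{lemma}\label{coslem}
Formula \eqref{cos} holds for every bounded chord-arc curve.
\end{lemma}

\begin{proof}
Let $\gamma$ be an arclength parametrization, of period $L$, and set
\[
 h(\delta)=\int_0^L\log\frac{|\gamma(s+\delta)-\gamma(s)|}{\delta}\,ds,
 \qquad0<\delta<L/2 .
\]
Then $h\le0$, and $h(0+)=0$ by dominated convergence. Let $E_\delta$ and
$M_\delta$ be the integral defining $E$ and the integral in \eqref{cos},
restricted to $\{d_\Gamma>\delta\}$. We have
\[
 \frac{\cos\theta}{|\gamma(s)-\gamma(t)|^2}
 =\partial_t\re\frac{\gamma'(s)}{\gamma(s)-\gamma(t)} .
\]
Integrate in $t$ and then in $s$, and use
$\int_0^L\partial_s\log|\gamma(s+\delta)-\gamma(s)|\,ds=0$. This shows that the
integral of the left side over $\{d_\Gamma>\delta\}$ is $2h'(\delta)+2L/\delta$.
The integral of $d_\Gamma^{-2}$ over that set is $2L/\delta-4$. Therefore
\[
 E_\delta-4-M_\delta=2h'(\delta).
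\]
Both $E_\delta$ and $M_\delta$ increase as $\delta\downarrow0$. If both limits
are infinite, we are done. Otherwise $2h'(\delta)$, and hence
$2h(\delta)/\delta$, tends to $\mu=E-4-M_{0+}$. Since $h\le0$, we get $\mu\le0$,
so $E<\infty$. The inequality $-\log x\le x^{-2}-1$ on $(0,1]$ now gives
$\int_0^{L/2}|h(\delta)|\delta^{-2}\,d\delta\le E<\infty$, which forces $\mu=0$.
\end{proof}

Consider the Gram determinants
\[
 D_n=\det\left(\frac1{2\pi}\int_\Gamma z^j\bar z^k\,|dz|\right)_{0\le j,k<n}.
\]

\begin{lemma}[\cite{Joh}]\label{gram}
The sequence $D_n$ increases to $e^{I(\Gamma)/24}$.
\end{lemma}

\begin{proof}
Let $p_k$ denote the power sums and $s_\lambda$ the Schur functions \cite{Mac}.
Expand the formal series of symmetric functions
\[
 \tau=\exp\Bigl(-\tfrac12\sum_{k,l}a_{kl}p_kp_l\Bigr)=\sum_\lambda c_\lambda s_\lambda .
\]
Evaluate it at $x_j=1/z_j$, $1\le j\le n$, where $|z_j|>1$, and multiply by
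$\Delta=\prod_{j<k}(x_j-x_k)$. By the definition of $a_{kl}$,
\[
 \Delta\tau=\pm\prod_j\sqrt{g'(z_j)}\ \prod_{j<k}x_jx_k\bigl(g(z_j)-g(z_k)\bigr).
\]
The first product is in the Hardy space $H^2$ of the polydisk, because $\Gamma$
is rectifiable, and the second is bounded. Andr\'eief's identity gives
$D_n=\|\Delta\tau\|_{H^2}^2/n!$. If $\lambda$ has at most $n$ parts, then
$\Delta s_\lambda=\det(x_j^{\lambda_k+n-k})$; these polynomials are orthogonal,
with squared norm $n!$. The other $s_\lambda$ vanish in $n$ variables. Hence
$D_n$ is the sum of $|c_\lambda|^2$ over partitions with at most $n$ parts. It
increases to $\|\tau\|^2$, computed in the Hall inner product.

Put $\xi_k=p_k/\sqrt k$. The monomials $\xi^m/\sqrt{m!}$ are orthonormal for
that inner product, and $\tau=\exp(-\frac12\xi^{t}G\xi)$. Setting $\xi_k=0$ for
$k>N$ replaces $G$ by its $N\times N$ corner $G_N$, and the resulting norms
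increase to $\|\tau\|$. The norm is invariant under unitary changes of
$\xi_1,\dots,\xi_N$, and by Takagi's factorization one such change makes the
symmetric matrix $G_N$ diagonal. In one variable,
\[
 \bigl\|e^{-\sigma\xi^2/2}\bigr\|^2=\sum_m\binom{2m}{m}\frac{\sigma^{2m}}{4^m}
 =(1-\sigma^2)^{-1/2}\qquad(0\le\sigma<1).
\]
Thus $\|\tau\|^2=\lim\det(1-G_NG_N^*)^{-1/2}=\det(1-GG^*)^{-1/2}$, and
\eqref{tt} applies.
\end{proof}

\textbf{Step 1: the determinant.}

The map $UF=(F\circ g)\sqrt{g'}$ is unitary from $L^2(\Gamma,|dz|/2\pi)$ onto
$L^2$ of the unit circle. Write the latter space as $H_+\oplus H_-$, where $H_+$
and $H_-$ are spanned by the $z^k$ with $k\ge0$ and $k<0$. Then
$UE_0^2(\Omega_e)=H_-$. Since $\mathcal C$ is a projection with kernel
$E_0^2(\Omega_e)$, there is a bounded operator $S:H_+\to H_-$ such that
\[
 U\mathcal CU^{-1}=\begin{pmatrix}1&0\\S&0\end{pmatrix},\qquad
 U\A U^{-1}=\begin{pmatrix}0&-S^*\\S&0\end{pmatrix}.
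\]

For $k\ge0$, let $F_k$ be the polynomial part at $\infty$ of
$U^{-1}z^k=(g^{-1})^k\sqrt{(g^{-1})'}$. It is monic of degree $k$, and
$UF_k-z^k\in H_-$. Therefore $\mathcal CU^{-1}z^k=F_k$, that is,
$UF_k=z^k+Sz^k$. The polynomials $F_0,\dots,F_{n-1}$ have the same Gram
determinant as $1,\dots,z^{n-1}$. If $P_n$ is the orthogonal projection onto the
span of $1,\dots,z^{n-1}$ in $H_+$, we obtain
\[
 D_n=\det(1+P_nS^*SP_n)\ge\tr(P_nS^*SP_n).
\]
By Lemma~\ref{gram}, $S$ is Hilbert--Schmidt and
$\det(1+S^*S)=e^{I(\Gamma)/24}$. As $\A^*\A$ is unitarily equivalent to
$S^*S\oplus SS^*$, the first formula follows.

\textbf{Step 2: the trace and the inequality.}

Since $\A$ is Hilbert--Schmidt, it has a square-integrable kernel with respect
to arclength. Testing on functions with disjoint supports identifies it as
\[
 A(z,\zeta)=\frac1{2\pi i}\left(\frac{T(\zeta)}{\zeta-z}
 -\frac{\overline{T(z)}}{\bar\zeta-\bar z}\right),\qquad
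 |A(z,\zeta)|^2=\frac{1-\cos\theta}{2\pi^2|z-\zeta|^2}.
\]
Lemma~\ref{coslem} gives the second formula. In terms of the singular values
$s_j$ of $\A$,
\[
 I=12\sum_j\log(1+s_j^2),\qquad M=2\pi^2\sum_js_j^2 .
\]
It follows that
\[
 \frac{\pi^2}{6}I\le M\le2\pi^2\bigl(e^{I/12}-1\bigr).
\]
Equality on the left forces $\A=0$, so that $I=0$ and $\Gamma$ is a circle. For
the ellipses $g(z)=z+a/z$ we have $G=\operatorname{diag}(a^k)$. Hence $I\to0$ as
$a\to0$, and the two bounds give $M/I\to\pi^2/6$. Part (1) is proved.

\section{Part (2) of Theorem \ref{main}}\label{sec:2}

\textbf{Step 1: reduce to smooth curves.}

We may assume that $\Gamma$ is bounded. For $r>1$, let $\Gamma_r$ be the image
of the unit circle under $g_r(z)=g(rz)/r$. Its Grunsky matrix is $DGD$ with
$D=\operatorname{diag}(r^{-k})$. The singular values of $DGD$ do not exceed
those of $G$, so \eqref{tt} gives
\begin{equation}\label{mono}
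 I(\Gamma_r)\le I(\Gamma).
\end{equation}
As $r\downarrow1$, on the unit circle $g_r\to g$ uniformly and $g_r'\to g'$
almost everywhere. Fatou's lemma in \eqref{cos} gives
$M(\Gamma)\le\liminf M(\Gamma_r)$. By M\"obius invariance it is therefore enough
to treat the curves of Section~\ref{sec:dens}.

\textbf{Step 2: estimate the contribution of one square.}

Assign each pair $z\ne\zeta$ of points of $\Gamma$ to the dyadic square
$Q\ni z$ with $\ell(Q)\le|z-\zeta|<2\ell(Q)$. Both points lie in $B_Q$. Let
$M_Q$ be the part of \eqref{cos} coming from the pairs assigned to $Q$. We claim
that
\begin{equation}\label{MQ}
 M_Q\le C\eps_Q^2 .
\end{equation}
If $Q$ is rough, we bound $M_Q$ by the square of the density. By
Lemma~\ref{local}(i),
\[
 M_Q\le2\left(\frac{L_{x_Q}(4\ell(Q))}{\ell(Q)}\right)^2
 \le C(1+\eps_Q^2)\le C\eps_Q^2 .
\]
If $Q$ is flat, put $e=(z-\zeta)/|z-\zeta|$ and write
$e^{i\theta}=(\bar cT(z))(\bar cT(\zeta))(c\bar e)^2$. By
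Lemma~\ref{local}(iii), $|(c\bar e)^2-1|=2|\im(c\bar e)|\le C\eps_Q$. Hence
\[
 1-\cos\theta=\tfrac12|e^{i\theta}-1|^2
 \le C\bigl(|T(z)-c|^2+|T(\zeta)-c|^2+\eps_Q^2\bigr),
\]
and \eqref{MQ} follows from parts (i) and (ii) of the same lemma.

\textbf{Step 3: add up the scales.}

By Lemma~\ref{count}, the flat squares contribute at most $CI$. Let $N(\lambda)$
be the number of squares with $\eps_Q>\lambda$. The same lemma gives
$N(\lambda)\le CI/\lambda^2$, and $N(\lambda)=0$ for $\lambda\ge C\sqrt I$. Thus
\[
 \sum_{Q\ \mathrm{rough}}\eps_Q^2
 \le\eps_0^2N(\eps_0)+2\int_{\eps_0}^\infty\lambda N(\lambda)\,d\lambda
 \le CI\log(2+I).
\]
This proves part (2).

\section{Part (3) of Theorem \ref{main}}\label{sec:3}

Suppose first that $\Gamma$ is smooth. We have $\beta(Q)\le C$ for every square,
and $\beta(Q)\le C\eps_Q$ for flat squares by Lemma~\ref{local}(iii).
Lemma~\ref{count} gives
\[
 \B(\Gamma)\le CN(\eps_0)+C\sum_{Q\ \mathrm{flat}}\eps_Q^2\le CI(\Gamma).
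\]
In general, write $\Gamma=m(\Gamma')$ with $m$ a M\"obius map and $\Gamma'$
bounded. Translate the curves $\Gamma'_r$ of Section~\ref{sec:2} by amounts
tending to $0$, so that they pass through $m^{-1}(\infty)$, and apply $m$. By
\eqref{mono}, we obtain smooth curves through $\infty$ of energy at most
$I(\Gamma)$, which converge to $\Gamma$ uniformly in the spherical metric. Each
$\beta(Q)$ is lower semicontinuous under this convergence, since $3Q$ is open.
Fatou's lemma gives $\B(\Gamma)\le CI(\Gamma)$.

For the opposite inequality we use the Dirichlet principle in the following
form.

\begin{lemma}\label{dir}
Let $v$ be harmonic and $\varphi$ locally Lipschitz on a domain $\Omega$, both
real. Suppose that, for every $\sigma>0$, the set $\{|v-\varphi|\ge\sigma\}$ is
compact in $\Omega$. Then
$\iint_\Omega|\nabla v|^2\,dA\le\iint_\Omega|\nabla\varphi|^2\,dA$.
\end{lemma}

\begin{proof}
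Test $\Delta v=0$ against
$\operatorname{sign}(v-\varphi)(|v-\varphi|-\sigma)_+$. With the Cauchy--Schwarz
inequality, this gives the assertion for the integrals over
$\{|v-\varphi|>\sigma\}$. Let $\sigma\to0$, and note that
$\nabla v=\nabla\varphi$ almost everywhere on $\{v=\varphi\}$.
\end{proof}

We also use Jones's theorem \cite{Jones} in the form recalled in \cite{B3}: for
every $\delta>0$, a bounded set $X\subset\C$ satisfies
\begin{equation}\label{tst}
 \mathcal H^1(X)\le(1+\delta)\diam X+C(\delta)\sum_Q\beta_X(Q)^2\ell(Q),
\end{equation}
where $\beta_X$ is defined with $X$ in place of $\Gamma$.

Let $\Omega$ be one side of $\Gamma$, and let $f$ and $v$ be the corresponding
functions $f_\pm$ and $v_\pm$. Koebe's estimates give
$|\nabla v|\le C/\dist(\cdot,\Gamma)$. Decompose $\Omega$ into dyadic Whitney
squares $R$, with centers $w_R$ and $\ell(R)\le\dist(R,\Gamma)\le6\ell(R)$, such
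that the sides of touching squares differ by a factor at most $4$. We call
touching squares neighbors. Let $\alpha_R$ be the angle of a line minimizing the
largest distance to $\Gamma\cap B(w_R,20\ell(R))$. Let $\varphi_R$ be a point of
$\alpha_R+\pi\mathbb Z$ closest to $v(w_R)$. For $K\ge200$, put
\[
 J_K(R)=\frac1{\ell(R)}\sum_{Q\subset B(w_R,K\ell(R))}\beta(Q)^2\ell(Q).
\]
A given $Q$ occurs for at most $CK^2$ squares $R$ of each size, and only when
$\ell(R)\ge\ell(Q)/2K$. Therefore
\begin{equation}\label{Jsum}
 \sum_RJ_K(R)\le C(K)\,\B(\Gamma)<\infty .
\end{equation}

\begin{lemma}\label{comp}
For every $\sigma\in(0,1)$ there is $K\ge200$, depending only on $\sigma$, such
that $J_K(R)\le1/K$ implies $|v-\varphi_R|\le\sigma$ on $R$ and on its
neighbors.
\end{lemma}

\begin{proof}
Otherwise there are curves $\Gamma_n$ and squares $R_n$ with $J_n(R_n)\le1/n$
for which the conclusion fails. Translate and dilate, together with the dyadic
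grid, so that $\ell(R_n)=1$ and $0$ is a point of $\Gamma_n$ closest to $R_n$.
For every fixed disk $B$, the width of $\Gamma_n\cap B$ tends to $0$. The sum in
\eqref{tst} for $X=\Gamma_n\cap B$ also tends to $0$: the squares of side at
most $\diam B$ are controlled by $J_n(R_n)$, and the larger ones by this width.
Hence
\begin{equation}\label{one}
 \limsup_n\operatorname{length}(\Gamma_n\cap B)\le\diam B .
\end{equation}

Let $\gamma_n:\R\to\Gamma_n$ be arclength parametrizations with
$\gamma_n(0)=0$. Along a subsequence they converge locally uniformly to a
$1$-Lipschitz map $\gamma$ with values in a line. By \eqref{one}, the segment
$\gamma([s,t])$ has diameter at least $t-s$ whenever $s<t$. So $\gamma$ is an
isometry, say $\gamma(t)=ct$.

Fix $a>0$. If $|\gamma_n(t)|<a$ for some $|t|\ge3a$, then $B(0,2a)$ contains the
disjoint arcs $\gamma_n((-2a,2a))$ and $\gamma_n((t-a,t+a))$, of total length
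$6a$. By \eqref{one} this is impossible for large $n$. It follows that
$\gamma_n\to\gamma$ uniformly on $\R\cup\{\infty\}$ in the spherical metric.

We may assume that $w_{R_n}\to w$, and then $w\notin c\R$. Precomposing with
increasing real affine maps, which does not change $v$, we arrange that the
conformal maps $f_n$ send a fixed point to $w$. By Rad\'o's theorem
\cite[Theorem~2.11]{Pom}, a subsequence converges uniformly on the closed
half-plane, in the spherical metric, to a conformal map onto the side of $c\R$
containing $w$. The limit fixes $\infty$, so it is affine. Thus, up to constants
in $\pi\mathbb Z$, the functions $v$ converge to $\arg c$ locally uniformly on
that side. The squares $R_n$ and their neighbors stay in a compact subset of it,
and $\alpha_{R_n}\to\arg c$ modulo $\pi$. So the conclusion holds for large $n$,
a contradiction.
\end{proof}

Fix the number $K$ corresponding to $\sigma=1/10$, and write $J=J_K$. We claim
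that neighbors $R$ and $R'$ satisfy
\begin{equation}\label{jump}
 |\varphi_R-\varphi_{R'}|^2\le CJ(R).
\end{equation}
The left side is always bounded, by Koebe's estimate, so we may assume
$J(R)\le1/K$. Let $Q\ni w_R$ be the dyadic square of side $128\ell(R)$. Then
$\beta(Q)^2\le J(R)$, and $3Q$ contains the disks used to define $\alpha_R$ and
$\alpha_{R'}$. These two disks have in common two points of $\Gamma$ at distance
at least $\ell(R)/4$ from each other. Both best lines pass within
$\ell(Q)\beta(Q)$ of these points, so
\[
 \dist(\varphi_R-\varphi_{R'},\pi\mathbb Z)\le C\sqrt{J(R)} .
\]
By Lemma~\ref{comp}, $|\varphi_R-\varphi_{R'}|\le\frac1{10}+\frac\pi2$. Hence
$|\varphi_R-\varphi_{R'}|$ is at most twice this distance, and \eqref{jump}
follows.

Take a Whitney partition of unity $\chi_R$, with $\chi_R$ supported in
$\frac98R$ and $|\nabla\chi_R|\le C/\ell(R)$, and set
$\varphi=\sum_R\varphi_R\chi_R$. By \eqref{jump},
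\[
 |\varphi-\varphi_R|+\ell(R)|\nabla\varphi|\le C\sqrt{J(R)}\qquad\text{on }R.
\]
With \eqref{Jsum}, this gives
$\iint_\Omega|\nabla\varphi|^2\,dA\le C\B(\Gamma)$. Since \eqref{Jsum} holds for
every $K$, Lemma~\ref{comp} shows that, for each $\sigma>0$, we have
$|v-\varphi|<\sigma$ outside finitely many Whitney squares. Lemma~\ref{dir} now
yields $\iint_\Omega|\nabla v|^2\,dA\le C\B(\Gamma)$. Adding the two sides and
using \eqref{wang}, we obtain $I(\Gamma)\le C\B(\Gamma)$. Part (3) is proved.

\section{Part (4) of Theorem \ref{main}}\label{sec:4}

The example is a double spiral. Fix a real function $\chi\in C_c^\infty((0,3))$
with $\chi(t)=t$ on $[1,2]$, and let $\Gamma_n$ be parametrized by
\[
 \gamma_n(t)=t\,e^{in\chi(|t|)},\qquad t\in\R .
\]
This is a smooth Jordan curve through $\infty$ which agrees with $\R$ outside
$B(0,3)$.

We have $\gamma_n'(t)=e^{in\chi(|t|)}(1+in|t|\chi'(|t|))$. So $T=e^{i\varphi}$
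on $\Gamma_n$, where
\[
 \varphi(w)=n\chi(|w|)+\arctan\bigl(n|w|\chi'(|w|)\bigr).
\]
This function vanishes outside $B(0,3)$, and $|\nabla\varphi|\le Cn$. The
branches of $v_\pm$ that vanish at $\infty$ agree with $\varphi$ on $\Gamma_n$.
By Lemma~\ref{dir} and \eqref{wang},
\begin{equation}\label{Iup}
 I(\Gamma_n)\le Cn^2 .
\end{equation}

Consider the arcs $X=\gamma_n([5/4,7/4])$ and $Y=\gamma_n([-2,-1])$. The length
of $X$ is at least $n/2$, and $d_{\Gamma_n}\ge2$ on $X\times Y$. Let $z\in X$
and $4\pi/n\le r\le1/4$. The disk $B(z,r)$ contains the polar rectangle
\[
 \bigl||\zeta|-|z|\bigr|\le r/4,\qquad|\arg(\zeta/z)|\le r/4 .
\]
The arc $Y$ meets each ray from $0$ at radii spaced $2\pi/n$ apart in $[1,2]$.
Hence it meets every radial segment of the rectangle at least
$\lfloor nr/4\pi\rfloor$ times. Since $|d\zeta|\ge|d\arg\zeta|$ on $Y$,
\[
 \operatorname{length}(Y\cap B(z,r))
 \ge\frac r2\left\lfloor\frac{nr}{4\pi}\right\rfloor\ge\frac{nr^2}{16\pi}.
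\]
Consequently,
\[
 \int_{Y\cap B(z,1/4)}\frac{|d\zeta|}{|z-\zeta|^2}
 \ge2\int_{4\pi/n}^{1/4}\operatorname{length}(Y\cap B(z,r))\,\frac{dr}{r^3}
 \ge\frac n{8\pi}\log\frac n{16\pi}.
\]
The integrand defining $E(\Gamma_n)=M(\Gamma_n)$ is nonnegative, and for these
pairs it is at least $\frac12|z-\zeta|^{-2}$. Integrating over $z\in X$ gives
\[
 M(\Gamma_n)\ge\frac{n^2}{32\pi}\log\frac n{16\pi}.
\]
By part (2), $I(\Gamma_n)\to\infty$. By \eqref{Iup},
$M(\Gamma_n)\ge C^{-1}I(\Gamma_n)\log(2+I(\Gamma_n))$ for large $n$. This
completes the proof of Theorem~\ref{main}.

\end{document}
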